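\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\L}{\mathbb L}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\oa}{\overline a}
\newcommand{\ua}{\underline a}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\title{Critical first passage percolation on the oriented lattice: explosion, growth and Gaussian fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the edge weights of the oriented square lattice vanish with exactly the critical probability $p_c$ of oriented percolation.
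Let $a_k$ be the quantile of the weights at level $p_c+(1-p_c)2^{-k}$.
We show that infinity is reached in finite time if and only if $\sum a_k<\infty$.
The passage time to distance $n$ along the diagonal has mean of order $\sum_{k\le\log n}a_k$ and variance of order $\sum_{k\le\log n}a_k^2$.
It is asymptotically Gaussian whenever the variance diverges.
No regularity of the weight distribution near zero is needed.
This solves a problem of Junge and proves three conjectures of Zhang.
The results also determine the diagonal fluctuations of undirected first passage percolation when the smallest weight is positive and has probability $p_c$.
\end{abstract}

\section{Introduction}

\subsection{The critical oriented model}

Let
\[
\L=\{(x,t)\in\Z^2:x+t\text{ is even}\}
\]
be the rotated square lattice, with an edge from each $(x,t)$ to $(x-1,t+1)$ and to $(x+1,t+1)$.
We call $t$ the height.
A path may use edges in both directions, and it is \emph{oriented} if all its steps go up.
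Let $p_c$ be the critical probability of oriented bond percolation on $\L$.

Throughout the paper $F$ is the distribution function of a law on $[0,\infty)$ with
\begin{equation}
F(0)=p_c .
\end{equation}
The edge weights are $\tau_e=F^{-1}(U_e)$, where the $U_e$ are independent and uniform on $(0,1)$ and $F^{-1}(u)=\inf\{x:F(x)\ge u\}$.
Edges of weight zero are \emph{open} and the others are \emph{closed}.
The open edges form a critical oriented percolation, so they contain no infinite oriented path.
The price of the closed edges that a long path needs is governed by the positive non-increasing sequence
\begin{equation}
a_k=F^{-1}\left(p_c+(1-p_c)2^{-k}\right),\qquad k=1,2,\dots
\end{equation}

\begin{definition}
Fix $\kappa\in(0,\infty]$.
The cost $\tau(\gamma)$ of a path $\gamma$ is the sum of its edge weights plus $\kappa$ for each downward step.
Let $T(u,v)$ be the infimum of the costs of paths from $u$ to $v$, and let $T_n=T((0,0),(0,2n))$.
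\end{definition}

The parameter $\kappa$ lets us treat two models together.
If $\kappa=\infty$, then $T_n$ is the directed first passage time from the origin to $(n,n)$ in $\Z^2$.
If $\kappa=2I$ with $0<I<\infty$, then $2nI+T_n$ is the usual undirected first passage time between the same points for the weights $I+\tau_e$.
Indeed, a path from $(0,0)$ to $(0,2n)$ with $d$ downward steps has $2n+2d$ edges.

\subsection{Reaching infinity in finite time}

Let $\rho$ be the infimum of the total weights of infinite oriented paths from the origin.
The next result needs no moment assumption.

\begin{theorem}\label{thm:explosion}
If $\sum_ka_k<\infty$, then $\rho<\infty$ almost surely.
Otherwise $\rho=\infty$ almost surely.
\end{theorem}

On the unoriented square lattice with $F(0)=1/2$, Zhang~\cite{Z99} found that both behaviours occur, and Damron, Lam and Wang~\cite{DLW17} proved the corresponding criterion.
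Their proof rests on invasion percolation and on near-critical four-arm estimates.
Junge~\cite{J20} raised the problem of finding an exact criterion for the oriented lattice, where the near-critical regime is much less understood.
He obtained $\rho<\infty$ for a class of power laws, assuming that the correlation length exponent $\nu_\parallel$ exists.

Junge's motivation was the \emph{critical frog model}.
A frog sleeps at each vertex of $\L$, and the origin is activated at time $0$.
When a vertex is activated, so is every vertex that can be reached from it by an open oriented path.
The frog of an activated vertex performs a rate one simple random walk along the upward edges and activates the vertices that it visits.
The model explodes if infinitely many vertices are activated in finite time.
Explosion is proved in~\cite{J20} for two frogs per site if $\nu_\parallel$ exists and is less than $2$, and it is conjectured there for one frog per site.

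\begin{corollary}\label{cor:frog}
The critical frog model on the oriented square lattice with one frog per site explodes almost surely.
\end{corollary}

\subsection{Growth and fluctuations along the diagonal}

We write $\asymp$ if the ratio of the two sides stays between positive constants that depend only on $F$ and $\kappa$.

\begin{theorem}\label{thm:mean}
If $\E\tau_e<\infty$, then for $n\ge2$,
\[
\E T_n\asymp\sum_{1\le k\le\log_2n}a_k .
\]
\end{theorem}

For the directed model, Zhang~\cite{Z08a} proved that $\E T_n\le C\sqrt n\log n$ under an exponential moment assumption, and that $\E T_n\to\infty$ for weights in $\{0,1\}$.
Conjectures 3, 4 and 5 of that paper state that $\E T_n=O(\log n)$, that $\E T_n$ is bounded for some $F$, and that $\E T_n\asymp\log n$ for weights in $\{0,1\}$.
All three follow from Theorem~\ref{thm:mean}.

\begin{theorem}\label{thm:fluct}
If $\E\tau_e^2<\infty$, then for $n\ge2$,
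\[
\Var T_n\asymp\sum_{1\le k\le\log_2n}a_k^2 .
\]
If also $\sum_ka_k^2=\infty$, then $(T_n-\E T_n)/\sqrt{\Var T_n}$ converges in law to a standard normal variable.
\end{theorem}

For example, let $F(x)=p_c+\exp(-x^{-b})$ for small $x>0$, so that $a_k$ is of order $k^{-1/b}$.
For $b<1$ the mean of $T_n$ is bounded.
For $1\le b<2$ the mean diverges but the variance is bounded.
For $b\ge2$ the fluctuations are Gaussian, with variance of order $\log\log n$ at $b=2$.

In the undirected model, Newman and Piza~\cite{NP95} proved a logarithmic lower bound on the variance when the minimal weight $I>0$ has probability less than $p_c$.
If this probability exceeds $p_c$, then under suitable moment assumptions the variance is bounded inside the percolation cone, see~\cite{Z08b}.
Auffinger and Damron~\cite{AD13} extended the logarithmic lower bound to the directions outside the cone.
At probability $p_c$ the cone consists of the diagonal alone.
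Theorem~\ref{thm:fluct} shows that in this remaining case the variance diverges exactly when $\sum_k a_k^2=\infty$.
Spece~\cite{S26} recently studied the limit shape of this model near the diagonal.
One step in that work bounds the expected cost of crossing a critical box by a constant.
We need a bound that tends to zero together with $a_k$.

For unoriented critical percolation, the analogues of Theorems~\ref{thm:mean} and~\ref{thm:fluct} are due to Chayes, Chayes and Durrett~\cite{CCD86} and Kesten and Zhang~\cite{KZ97} for special weights, and to~\cite{DLW17} in general.
Two tools of these papers are missing in the oriented setting.
The first is a count of the closed edges on a near-critical crossing.
We replace it by Proposition~\ref{prop:sparse}, by which a bounded number of closed edges from a polynomially sparse random set is enough to cross a box.
The second is the presence of open circuits, which cut a passage time into pieces.
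We replace it by Proposition~\ref{prop:glue}, by which the passage times of consecutive annuli are almost additive.
The only result on critical oriented percolation that we use is the box-crossing theorem of Duminil-Copin, Tassion and Teixeira~\cite{DTT18}.
Our method gives orders of magnitude and does not identify the constants.

Section~\ref{s:boxes} sets up boxes and their critical scales.
Section~\ref{s:scales} states the main estimates on passage times.
From these we deduce Theorem~\ref{thm:explosion}, Corollary~\ref{cor:frog} and Theorem~\ref{thm:mean} in Section~\ref{s:mean}, and Theorem~\ref{thm:fluct} in Section~\ref{s:fluct}.
The longer proofs of the estimates are collected in Section~\ref{s:proofs}.

\section{Crossings of boxes}\label{s:boxes}

\subsection{Corridors}

A $u\times v$ \emph{box} is a set $z+[0,u]\times[0,v]$ with $z\in\L$ and with $u,v$ positive even integers.
A \emph{crossing} of a box is a path inside it from one side to the opposite side.
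We consider three directions: upward, leftward and rightward.
The last two are called sideways.
The \emph{crossing cost} in a given direction is the least cost of such a crossing.
A crossing is \emph{open} if it is oriented and all its edges are open, that is, if it has cost zero.
By planarity, an upward and a sideways crossing of the same box share a vertex.

A \emph{corridor} is a sequence of boxes $Q_0\to Q_1\to\dots\to Q_r$, $r\ge1$, in which upward and sideways moves alternate.
In an upward move, $Q_i$ lies above $Q_{i-1}$ and has the same horizontal extent.
In a sideways move, $Q_i$ lies to the left or to the right of $Q_{i-1}$ and has the same vertical extent.
In both cases the two interiors are disjoint.
The $i$th \emph{leg} is the convex hull of $Q_{i-1}\cup Q_i$, taken with the direction of the move.
The cost of the corridor is the sum of the crossing costs of its legs.

\begin{lemma}\label{lem:corridor}
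The union of the legs contains a path whose cost is at most that of the corridor, which begins with a crossing of $Q_0$ in the direction of the first move and ends with a later crossing of $Q_r$ in the direction of the last move.

In particular, suppose that the first and last moves are sideways.
Then for any upward crossings $\gamma$ of $Q_0$ and $\gamma'$ of $Q_r$ there are $u\in\gamma$ and $u'\in\gamma'$ such that $T(u,u')$ is at most the cost of the corridor.
\end{lemma}

\begin{proof}
An optimal crossing of the $i$th leg begins with a crossing of $Q_{i-1}$ and ends with a later crossing of $Q_i$.
The two crossings of $Q_i$ obtained from the legs $i$ and $i+1$ are perpendicular.
We pass from one leg to the next at a common vertex of these two crossings.
\end{proof}

A \emph{staircase} is a corridor of adjacent cells in a grid of $W\times S$ boxes.
Its legs are \emph{dominoes}: $2W\times S$ boxes crossed sideways and $W\times2S$ boxes crossed upward.
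Consider a $u\times v$ box.
Staircases that zigzag in two columns, or climb steadily in one direction, give the following bounds.
\begin{itemize}
\item[(S1)] If $u\ge2W$, its upward crossing cost is bounded by the sum of at most $2\lceil v/S\rceil$ domino costs.
\item[(S2)] If $\lceil u/W\rceil\le v/S$, each sideways crossing cost is bounded by the sum of at most $2\lceil u/W\rceil$ domino costs.
\end{itemize}

\subsection{The critical scales}

Let $H(u,v)$ and $V(u,v)$ be the probabilities that $[0,u]\times[0,v]$ has an open rightward and an open upward crossing.
The following is Theorem 1.3 together with Remark 2.5 in~\cite{DTT18}.

\begin{theorem}\label{thm:DTT}
There are integers $w_n$ for which $H(3w_n,n)$ and $V(w_n,3n)$ are bounded away from $0$ for large $n$.
For each $\Delta>1$, the probabilities $H(w_n,\Delta n)$ and $V(\Delta w_n,n)$ are bounded away from $1$.
\end{theorem}

The lower bound on $V$ forces $w_n\to\infty$.
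Let $w(n)$ be $w_n$ rounded up to an even integer.
For large even $n$ and every positive integer $\Delta$ we then have
\begin{equation}\label{box}
H(2w(n),n),\ V(w(n),2n)\ge c,\qquad H(w(n),\Delta n),\ V(\Delta w(n),n)\le1-c_\Delta
\end{equation}
with $c,c_\Delta>0$.
The next comparison is essentially contained in~\cite{DTT18}, see also Section 4.1 of~\cite{S26}.
We derive it from \eqref{box} in Subsection~\ref{ss:ratio}.

\begin{lemma}\label{lem:ratio}
There is an even integer $L\ge32$ such that $4w(n)\le w(Ln)\le Lw(n)/8$ for all large even $n$.
\end{lemma}

We set $D=4L$ and $\eta=1/(2D^2)$.
The cells of \emph{scale} $k\ge0$ have height and width
\[
S_k=S_0L^k,\qquad W_k=\Gamma w(S_k).
\]
Let $h_k$ and $v_k$ be the costs of a sideways and of an upward domino of scale $k$.
Cut these dominoes into columns of width $w(S_k)$.
By \eqref{box} and independence, we can fix the integer $\Gamma$ so that
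\begin{equation}\label{Gamma}
\P(v_k>0)\le\eta,\qquad\P(h_k=0)\le1/2 .
\end{equation}
We take $S_0$ to be a multiple of $32$.
We choose it so large that \eqref{box} and Lemma~\ref{lem:ratio} apply to every $n=S_k$, and that $4W_k\le S_k$ for all $k$.

A box is a \emph{$(k,A)$-box} if its width is within a factor $A$ of $W_k$ and its height is within a factor $A$ of $S_k$.

\begin{lemma}\label{lem:boxes}
For each $A\ge1$ there are $m,C,c>0$ with the following properties for every $k\ge m$, every $(k,A)$-box and each of the three directions.
The crossing cost is bounded by a sum of at most $C$ domino costs of scale $k-m$.
The probability of an open crossing lies in $[c,1-c]$.
\end{lemma}

\begin{proof}
Choose $m$ with $4^m\ge2A$ and $A\Gamma(L/8)^m+1\le L^m/A$, and put $n=S_{k-m}$.
By Lemma~\ref{lem:ratio}, the bounds (S1) and (S2) apply with cells of scale $k-m$.
This is the first claim.
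They also apply with $w(n)\times n$ cells, so \eqref{box} and the Harris inequality give the lower bound on the probability.
Finally, an open crossing of the box contains an open sideways crossing of a fixed $w(n)\times\Delta n$ box or an open upward crossing of a fixed $\Delta w(n)\times n$ box, according to its direction.
Here $\Delta=\lceil A\Gamma L^m\rceil$, so \eqref{box} gives the upper bound.
\end{proof}

\section{Passage times between scales}\label{s:scales}

\subsection{The cost of one scale}

The first main estimate says that a large domino can be crossed with a few edges of small weight.
Its proof is in Subsection~\ref{ss:sparse}.

\begin{proposition}\label{prop:sparse}
There are $m<\infty$ and $\delta>0$ such that for all large $k$ the following holds with probability at least $1-\eta$.
The box $[0,2W_k]\times[0,S_k]$ has an oriented rightward crossing with at most $m$ closed edges, and each of these satisfies $U_e\le p_c+(1-p_c)2^{-\delta k}$.
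\end{proposition}

Put $a_0=a_1$ and fix an integer $\nu$ with $2^\nu\ge L^3$.
We use the non-increasing sequences
\[
\oa_k=a_{\lfloor\delta k/2\rfloor}+2^{-k/2},\qquad\ua_k=\min(\kappa,a_{\nu k}).
\]
A partial sum of a positive non-increasing sequence changes by a bounded factor when the number of terms does.
Hence for $q=1,2$ and $N\ge1$,
\begin{equation}\label{sums}
\sum_{k=1}^N\oa_k^q\asymp\sum_{k=1}^N\ua_k^q\asymp\sum_{k=1}^Na_k^q .
\end{equation}

The ratio $\oa_k/\ua_k$ can be arbitrarily large, so we also need the actual cost of scale $k$.
Let $b_k=\inf\{x\ge0:\P(h_k>x)\le\eta\}$.
Then
\begin{equation}\label{quantile}
\P(h_k>b_k)\le\eta\le\P(h_k\ge b_k).
\end{equation}
We smooth this sequence by setting $\beta_k=2^{-k}+\sum_{j=0}^k2^{-j}b_{k-j}$.
Since $\beta_k=b_k+\beta_{k-1}/2$, for $0\le i<j$ we have
\begin{equation}\label{betasum}
\sum_{i<k\le j}\beta_k\le\beta_i+2\sum_{i<k\le j}b_k .
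\end{equation}
We write $\|\cdot\|_q$ for the $L^q$ norm.
The next lemma is proved in Subsection~\ref{ss:moments}.

\begin{lemma}\label{lem:moments}
For large $k$ we have $\ua_k\le b_k\le\beta_k\le C\oa_k$.
For each $A$ and all large $k$, every crossing cost $Z$ of a $(k,A)$-box satisfies $\E\min(Z,1)\le C_A\beta_k$.
If $\E\tau_e<\infty$, then also $\|Z\|_8\le C_A\beta_k$.
\end{lemma}

\subsection{Annuli and the reference path}

Let $K$ be a large multiple of $4$, and let $k_0$ be large depending on $K$.
From now on the constants $c,C$ may depend on $K$, but $C_0,C_1,C_2$ do not.
Define
\[
B_k=[-KW_k,KW_k]\times[-S_k/2,S_k/2].
\]
For $k_0\le i<j$ let $X_{i,j}$ be the least cost of a path from $\partial B_i$ to $\partial B_j$.
It depends only on the edges that are in $B_j$ and not in $B_i$.
Hence for $i<j<l$,
\begin{equation}\label{superadd}
X_{i,l}\ge X_{i,j}+X_{j,l},
\end{equation}
and variables that belong to disjoint intervals $(i,j]$ are independent.

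Let $\pi$ be a path from $\partial B_i$ to $\partial B_j$, and let $i<k\le j$.
We denote by $\pi^k$ the part of $\pi$ that ends at its first visit to $\partial B_k$ and starts at its last earlier visit to $\partial B_{k-1}$.
These parts follow each other along $\pi$.
We say that $\pi$ is \emph{tame at $k$} if $\pi^k$ ends on the top side of $B_k$, and \emph{wild at $k$} otherwise.

The two boxes $\pm[KW_k/2,KW_k]\times[-S_k/2,S_k/2]$ are the \emph{flanks} of $B_k$.
Each is a row of $K/4$ sideways dominoes of scale $k$.
In each flank count the dominoes whose outward crossing cost is at least $b_k$.
Let $Y_k$ be $b_k$ times the smaller of the two counts.
The $Y_k$ are independent and $Y_k\le Kb_k$.
By \eqref{quantile} and the law of large numbers, if $K$ is large then for all $k$,
\begin{equation}\label{Ylower}
\P(Y_k\ge\eta Kb_k/8)\ge15/16 .
\end{equation}

\begin{lemma}\label{lem:wild}
Let $k>k_0$.
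If $\pi$ is wild at $k$, then $\tau(\pi^k)\ge Y_k$.
Moreover $\P(X_{k-1,k}\ge\ua_k)\ge c$.
\end{lemma}

\begin{proof}
If $\pi^k$ ends on the left or right side, then it crosses every domino of one flank outward.
If it ends on the bottom, then it costs at least $\kappa(S_k-S_{k-1})/2$.
This exceeds $Kb_k$ for large $k$, because $b_k$ is bounded.

If $X_{k-1,k}=0$, then there is an open outward crossing of a flank or an open upward crossing of $[-KW_k,KW_k]\times[S_k/4,S_k/2]$.
By Lemma~\ref{lem:boxes} and the Harris inequality, $\P(X_{k-1,k}>0)$ is bounded away from zero.
The box $B_k$ has $O(L^{2k})$ edges.
So with probability tending to one, none of them has $p_c<U_e\le p_c+(1-p_c)2^{-\nu k}$.
On this event every path in $B_k$ with positive cost costs at least $\ua_k$.
\end{proof}

Next we build a cheap reference path near the vertical axis.
It uses the columns and rows
\[
\begin{gathered}
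I_k=[W_k,2W_k],\qquad I_k^*=[-KW_k,KW_k],\qquad I_k^+=[KW_k,(K+1)W_k],\\
J_k^r=[rS_k/16,(r+1)S_k/16].
\end{gathered}
\]
Here and below, ties between optimal paths are broken by a fixed rule.
Let $\gamma_k$ be an optimal upward crossing of $I_k\times[S_k/16,S_{k+1}/8]$.
Let $z_k\in\partial B_k$ be its first vertex at height $S_k/2$.
Let $R_k$ be the sum of $\tau(\gamma_{k-1})$, $\tau(\gamma_k)$ and the cost of the corridor $I_{k-1}\times J_k^1\to I_k\times J_k^1$.
Let $R_k^*$ be the sum of $R_k$ and the costs of the two corridors
\begin{equation}\label{ramps}
\begin{gathered}
I_{k-1}\times J_k^1\to I_k^+\times J_k^1\to I_k^+\times J_k^2\to I_k^*\times J_k^2,\\
I_k^*\times J_k^3\to I_k^+\times J_k^3\to I_k^+\times J_k^4\to I_k\times J_k^4 .
\end{gathered}
\end{equation}
Both $R_k$ and $R_k^*$ depend only on the edges between the heights $S_{k-1}/16$ and $S_{k+1}/8$.
The definition of $R_k$ does not involve $K$.
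If $\E\tau_e<\infty$, then Lemma~\ref{lem:moments} gives for $k\ge k_0$ that
\begin{equation}\label{Rbound}
\|R_k\|_8\le C_0\beta_k\le C_1\oa_k,\qquad\|R_k^*\|_8\le C\beta_k .
\end{equation}

\begin{lemma}\label{lem:tame}
For $k>k_0$ we have $T(z_{k-1},z_k)\le R_k$.
If $\pi$ is tame at $k$, then there are vertices $y_k,y_k'$, in this order along $\pi^k$, with $T(z_{k-1},y_k)\le R_k^*$ and $T(y_k',z_k)\le R_k^*$.
\end{lemma}

\begin{proof}
After $z_{k-1}$, the path $\gamma_{k-1}$ crosses $I_{k-1}\times J_k^1$ upward.
Before $z_k$, the path $\gamma_k$ crosses $I_k\times J_k^1$ and $I_k\times J_k^4$ upward.
If $\pi$ is tame at $k$, then $\pi^k$ crosses $I_k^*\times J_k^2$ and later $I_k^*\times J_k^3$ upward.
Apply Lemma~\ref{lem:corridor} to the three corridors.
\end{proof}

The second main estimate says that it is cheap to move both ends of an optimal annulus crossing to the reference path.
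Its proof is in Subsection~\ref{ss:glue}.

\begin{proposition}\label{prop:glue}
Let $\E\tau_e<\infty$.
For every large enough $K$ and all $k_0\le i<j$,
\[
\|T(z_i,z_j)-X_{i,j}\|_3\le C\oa_i .
\]
\end{proposition}

We have $X_{i,j}\le T(z_i,z_j)$, and $T$ satisfies the triangle inequality.
Together with \eqref{superadd}, the proposition therefore gives for $k_0\le n_0<\dots<n_s$ that
\begin{equation}\label{additive}
\Big\|X_{n_0,n_s}-\sum_{r=0}^{s-1}X_{n_r,n_{r+1}}\Big\|_3\le C\sum_{r=0}^{s-1}\oa_{n_r}.
\end{equation}

\section{Explosion and the growth of the mean}\label{s:mean}

Since $2W_{k_0}\le S_{k_0}/2$, there is an oriented path in $B_{k_0}$ from the origin to $z_{k_0}$.
So $T(0,z_{k_0})$ is at most the sum of the finitely many weights in $B_{k_0}$.

\begin{proof}[Proof of Theorem~\ref{thm:explosion}]
Take $\kappa=\infty$.
If $\sum a_k<\infty$, then $\sum_{k>k_0}\E\min(R_k,1)<\infty$ by Lemma~\ref{lem:moments} and \eqref{sums}.
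Each $R_k$ is finite, so $\sum_{k>k_0}R_k<\infty$ almost surely.
By Lemma~\ref{lem:tame}, there is an infinite oriented path of finite weight through $0,z_{k_0},z_{k_0+1},\dots$.

Conversely, we have $\rho\ge\sum_{k>k_0}X_{k-1,k}$, and the terms are independent.
If $\sum a_k=\infty$, then $\sum_k\E\min(X_{k-1,k},1)=\infty$ by Lemma~\ref{lem:wild} and \eqref{sums}.
So the series diverges almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frog}]
Give each edge $e$ an independent exponential clock $\theta_e$ of mean $2$, and let $e'$ be the other edge with the same lower endpoint.
We let the frog of that endpoint make its first jump along the edge with the smaller clock, at time $\min(\theta_e,\theta_{e'})$ after its activation.
Put $\tau_e=\theta_e$ for closed edges and $\tau_e=0$ for open edges.
Then $a_k=O(2^{-k})$, so $\P(\rho\le x)>0$ for some $x$ by Theorem~\ref{thm:explosion}.

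Call an oriented path $\gamma$ feasible if $\theta_e<\theta_{e'}$ for each of its closed edges.
The end of a feasible path is activated at most $\tau(\gamma)$ later than its start.
Let $\pi_n$ be the first, in a fixed ordering, of the cheapest oriented paths from the origin to height $n$.
Fix $\gamma$, and condition on the set of open edges and on the clocks of $\gamma$.
The events $\{\pi_n=\gamma\}$ and $\{\gamma\text{ is feasible}\}$ are increasing in the other clocks.
The second has conditional probability $e^{-\tau(\gamma)/2}$.
The Harris inequality and a sum over $\gamma$ give
\[
\P(\pi_n\text{ is feasible},\ \tau(\pi_n)\le x)\ge e^{-x/2}\P(\rho\le x).
\]
Let $E$ be the event that an infinite feasible path of finite weight starts at the origin.
Letting $n\to\infty$ and using compactness, we get $\P(E)>0$.

Following the smaller clock at each vertex gives a feasible path from the origin to height $n$.
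This path is determined by the edges below that height.
Hence, given these edges, $E$ has conditional probability at least $\P(E)$.
L\'evy's zero-one law yields $\P(E)=1$.
\end{proof}

The next lemma reduces $T_n$ to annulus passage times.
For large $n$ define $N$ by $S_N\le n<S_{N+1}$, so that $N\asymp\log n$.

\begin{lemma}\label{lem:p2p}
Let $q\in\{1,2\}$ and $\E\tau_e^q<\infty$.
For large $n$ there is an independent copy $X'_{k_0,N}$ of $X_{k_0,N}$ with
\[
\|T_n-X_{k_0,N}-X'_{k_0,N}\|_q\le C .
\]
\end{lemma}

\begin{proof}
Reflection in the line $t=n$, combined with the reversal of paths, preserves the law of all costs.
We mark the reflected constructions by primes.
The boxes $B_N$ and $B_N'$ are disjoint.
So $X_{k_0,N}$ and $X'_{k_0,N}$ are independent, and their sum is at most $T_n$.

For an upper bound we go from the origin to $(0,2n)$ through $z_{k_0},z_N,z_N',z_{k_0}'$.
The costs of the first and last parts are bounded in $L^q$.
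The second and fourth parts are handled by Proposition~\ref{prop:glue}.
For the middle part let $J=[S_N/2,S_N]$ and $J'=2n-J$.
The path $\gamma_N$ crosses $I_N\times J$ after $z_N$, and $\gamma_N'$ crosses $I_N\times J'$ before $z_N'$.
Hence $T(z_N,z_N')$ is at most $\tau(\gamma_N)+\tau(\gamma_N')$ plus the cost of the corridor
\[
I_N\times J\to[0,W_N]\times J\to[0,W_N]\times J'\to I_N\times J' .
\]
This is bounded in $L^8$ by Lemma~\ref{lem:moments}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
By \eqref{superadd} and Lemma~\ref{lem:tame},
\[
\sum_{k_0<k\le N}X_{k-1,k}\le X_{k_0,N}\le\sum_{k_0<k\le N}R_k .
\]
Take expectations and use Lemma~\ref{lem:wild}, \eqref{Rbound}, \eqref{sums} and Lemma~\ref{lem:p2p}.
For large $n$ this gives $c\sum_{k=1}^Na_k-C\le\E T_n\le C\sum_{k=1}^Na_k$.
Also $T_n$ is at least the minimum of the four weights at the origin, so $c\le\E T_n<\infty$ for all $n\ge2$.
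The theorem follows since $N\asymp\log n$.
\end{proof}

\section{Fluctuations}\label{s:fluct}

In this section $\E\tau_e^2<\infty$ and $\sigma_N^2=\sum_{k=1}^Na_k^2$.
We use the Marcinkiewicz--Zygmund inequality in the form
\begin{equation}\label{MZ}
\Big\|\sum_r\xi_r\Big\|_q^2\le C(q)\sum_r\|\xi_r\|_q^2
\end{equation}
for independent centred variables and $q\ge2$.
The upper bound comes from repeated halving.
Chatterjee and Dey~\cite{CD13} used decompositions of this kind for thin cylinders.

\begin{lemma}\label{lem:upper}
For $k_0\le i<j$ we have $\|X_{i,j}-\E X_{i,j}\|_3\le C\oa_i\sqrt{j-i}$.
\end{lemma}

\begin{proof}
Split $(i,j]$ into two integer intervals whose lengths differ by at most one.
Repeat this until all intervals have length one.
A split of $(p,r]$ at $q$ has the defect $X_{p,r}-X_{p,q}-X_{q,r}$.
Its $L^3$ norm is at most $C\oa_i$ by \eqref{additive}.

The variable $X_{i,j}$ is the sum of all defects and of the independent variables $X_{k-1,k}\le R_k$ for $i<k\le j$.
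There are at most $2^d$ splits at depth $d$, and their defects are independent.
Splits only occur at depths with $2^d<j-i$.
Apply \eqref{MZ} to the centred variables $X_{k-1,k}$ and, separately, to the centred defects of each depth.
The claim follows by summing a geometric series.
\end{proof}

For the lower bound we may discard the blocks of scales in which $a_k$ drops sharply.
By \eqref{sums} and monotonicity, for $N\ge2$,
\[
\sum_{i\le N/2}i\,\ua_{2i}^2\asymp\sum_{i\le N/2}i\,\oa_i^2\asymp\sigma_N^2,
\]
where $i$ runs over the powers of two.
Call such an $i$ \emph{regular} if $\oa_i\le C_2\ua_{2i}$.
The other values of $i$ contribute at most $C_2^{-2}$ times the second sum to the first sum.
So we can fix $C_2$, independently of $K$, such that
\begin{equation}\label{regular}
\sum_{i\le N/2,\ i\text{ regular}}i\,\ua_{2i}^2\ge c\sigma_N^2 .
\end{equation}
In the rest of this section we also require $K\ge128C_1C_2/\eta$.

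\begin{lemma}\label{lem:lower}
For all large regular $i$ we have $\Var X_{i,2i}\ge c\,i\,\ua_{2i}^2$.
\end{lemma}

\begin{proof}
Write $X=X_{i,2i}$ and $\ua=\ua_{2i}$, and let $\pi$ be an optimal path for $X$.
We have $b_k\ge\ua$ for $i<k\le2i$.
By Lemma~\ref{lem:wild}, \eqref{Ylower} and \eqref{Rbound},
\[
\frac{\eta K\ua}8\sum_{i<k\le2i}\Big(\P(\pi\text{ is wild at }k)-\frac1{16}\Big)\le\E X\le C_1C_2\,i\,\ua .
\]
Thus the expected number of wild scales is at most $i/8$.

By Lemma~\ref{lem:wild} and independence, there is an $m$ such that $\P(X_{k,k+m}\ge\ua)\ge3/4$ whenever $i<k<2i-m$.
For these $k$, let $A_k$ be the event that $X_{k,k+m}\ge\ua$ and that $\pi$ is tame at $k$ and at $k+m+1$.
For large $i$,
\begin{equation}\label{manyA}
\sum_k\P(A_k)\ge\frac34(i-m-1)-\frac i4\ge\frac i3 .
\end{equation}

Let $G_k$ be the event that $R_l^*=0$ for $k\le l\le k+m+1$.
It is decreasing in the weights, and $\P(G_k)\ge c$ by Lemma~\ref{lem:boxes} and the Harris inequality.
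By the Harris inequality and Strassen's theorem, we can couple $\tau$ with weights $\tilde\tau\le\tau$ that have the law of $\tau$ conditioned on $G_k$.
Suppose that $A_k$ occurs for $\tau$.
Apply Lemma~\ref{lem:tame} to the path $\pi$ and the weights $\tilde\tau$.
It shows that a vertex of $\pi^k$ is joined to a vertex of $\pi^{k+m+1}$ at $\tilde\tau$-cost zero.
The part of $\pi$ between these vertices has $\tau$-cost at least $X_{k,k+m}\ge\ua$.
So $X(\tilde\tau)\le X(\tau)-\ua$ on $A_k$, while $X(\tilde\tau)\le X(\tau)$ always.
It follows that
\[
|\Cov(X,\mathbf 1_{G_k})|=\P(G_k)\big(\E X-\E[X\mid G_k]\big)\ge c\,\ua\,\P(A_k).
\]

The events $G_k$ are independent when $k$ runs over a residue class modulo $m+4$, since they depend on disjoint ranges of heights.
Bessel's inequality in each class gives
\[
(m+4)\Var X\ge c\,\ua^2\sum_k\P(A_k)^2 .
\]
The last sum is at least $i/9$ by \eqref{manyA} and the Cauchy--Schwarz inequality.
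\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
By \eqref{sums} and monotonicity,
\begin{equation}\label{abound}
\oa_k\le C\min\big(1,\sigma_N/\sqrt k\big)\qquad\text{for }1\le k\le N.
\end{equation}
Cut $(k_0,N]$ at the points $n_r=\min(k_0+r^3,N)$, $r\ge0$.
For $n_r<N$ let $\xi_r=X_{n_r,n_{r+1}}-\E X_{n_r,n_{r+1}}$.
These variables are independent.
By \eqref{additive} and \eqref{abound},
\begin{equation}\label{approx}
\Big\|X_{k_0,N}-\E X_{k_0,N}-\sum_r\xi_r\Big\|_3\le C\sum_{r\ge1}\min\big(1,\sigma_Nr^{-3/2}\big)\le C\sigma_N^{2/3}.
\end{equation}
Lemma~\ref{lem:upper} gives $\|\xi_r\|_3\le C(r+1)\oa_{n_r}$.
We have $(r+1)^2\le4(n_r-n_{r-1})$ if $r\ge1$ and $n_r<N$.
Using this fact and \eqref{abound}, we obtain
\begin{equation}\label{lyapunov}
\sum_r\|\xi_r\|_3^2\le C\sigma_N^2,\qquad\max_r\|\xi_r\|_3\le C\sigma_N^{2/3}.
\end{equation}
Together with Lemma~\ref{lem:p2p}, this proves $\Var T_n\le C\sigma_N^2$.

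Raising the four weights at the origin from $0$ to values at least $a_1$ raises $T_n$ by at least $a_1$.
Both situations have positive probability.
So the conditional expectation of $T_n$ given these four weights has variance at least $c$, and $c\le\Var T_n<\infty$ for all $n\ge2$.
This completes the proof if $\sigma_N$ is bounded.

Suppose now that $\sigma_N\to\infty$, and cut $(k_0,N]$ at the powers of two instead.
By \eqref{abound}, the error in \eqref{additive} is again $O(\sigma_N^{2/3})$.
By Lemma~\ref{lem:lower} and \eqref{regular}, the sum of the independent pieces has variance at least $c\sigma_N^2-C$.
Hence $\Var X_{k_0,N}\ge c\sigma_N^2$ for large $N$.
By Lemma~\ref{lem:p2p} and \eqref{approx}, the same lower bound holds for $T_n$ and for $\sum_r\xi_r$.
This proves the claim on the variance.

Finally, \eqref{lyapunov} gives $\sum_r\E|\xi_r|^3\le C\sigma_N^{8/3}=o(\sigma_N^3)$.
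So $\sum_r\xi_r$ is asymptotically normal by Lyapunov's theorem.
The variable $T_n-\E T_n$ differs by $o(\sigma_N)$ in $L^2$ from the sum of two independent copies of $\sum_r\xi_r$.
The central limit theorem follows.
\end{proof}

\section{Proofs of the crossing estimates}\label{s:proofs}

\subsection{Comparison of scales}\label{ss:ratio}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
Write $w=w(n)$.
If $w(Ln)<4w$, then \eqref{box} gives
\[
c\le V(4w,2Ln)\le V(4w,n)^{2L}\le(1-c_4)^{2L}.
\]
This is false for large $L$, which proves the lower bound.

For the upper bound we use strict subadditivity, as in~\cite{DTT18}.
Call an open oriented path admissible if it starts in $\{x\le0,\ t\ge0\}$.
Let $M_n$ be the least even $y\ge0$ such that all admissible paths stay in $\{x\le y\}$ up to height $n$.
By \eqref{box}, $\P(M_n\ge2w)\ge c$ and $\P(M_n>jw)\le(1-c_1)^j$.
Hence $\E M_n\asymp w$, and $\P(2w\le M_n\le\Delta w)\ge c/2$ for a fixed integer $\Delta$.
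Restarting from the half-plane $\{x\le M_n\}$ at height $n$ shows that $\E M_{2n}\le2\E M_n$.

Let $M^\circ\le M_{2n}$ be the least even $y\ge0$ such that no admissible path is to the right of $y$ at height $2n$.
Restarting from $\{x\le M^\circ\}$ at that height gives a copy $M'$ of $M_{2n}$, independent of $(M_{2n},M^\circ)$, with
\begin{equation}\label{strict}
M_{4n}\le\max(M_{2n},M^\circ+M')=M_{2n}+M'-\min(M',M_{2n}-M^\circ).
\end{equation}

Suppose that $2w\le M_n\le\Delta w$.
Suppose also that between the heights $n$ and $2n$ there is no open rightward crossing of the column $[0,w]$ or of the column $[\Delta w,(\Delta+1)w]$, and no open upward crossing of $[0,(\Delta+1)w]$.
An admissible path that is in $\{x\ge w\}$ at height $2n$ would contain one of these three crossings.
So $M^\circ\le w$ and $M_{2n}-M^\circ\ge w$.
By \eqref{box}, independence and the Harris inequality, this situation has probability bounded away from zero.

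Taking expectations in \eqref{strict} gives $\E M_{4n}\le(4-c')\E M_n$ for some $c'>0$.
Thus $w(4^jn)\le C(4-c')^jw(n)$, and we take $L=4^j$ with $j$ large.
\end{proof}

\subsection{Crossings with a few cheap edges}\label{ss:sparse}

We grow the sets that can be reached with $0,1,2,\dots$ cheap closed edges, and we use the fresh randomness outside each of them.
This kind of exploration is standard.
It appears in~\cite{Z08a}, and in~\cite{VV23} it gives logarithmic bounds for a distance defined by coalescing random walks.
Here only a polynomially small fraction of the closed edges is cheap.
We therefore have to show that each set has polynomially many useful exits.

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Write $W=W_k$ and $S=S_k$.
We regard oriented paths as functions of the height.
Two such paths cannot change their order without meeting.
Put
\[
\ell=\lfloor k/(2\log_2L)\rfloor,\qquad s=S_02^k,\qquad M=\lceil2^{2\delta k}\rceil,
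\]
where $\delta\le1/2$ is chosen below.
For large $k$ we have $S_{2\ell}\le s\le W$ and $Ms\le S/2$.

\medskip\noindent\emph{Step 1: fast open paths are rare.}
Let $\Lambda$ be a positive integer.
Call a scale $j\in(\ell,2\ell]$ \emph{bad at $z\in\L$} if one of the two boxes
\begin{equation}\label{sides}
z+\big(\pm[\Lambda W_j,2\Lambda W_j]\big)\times[-S_j,S_j]
\end{equation}
has an open sideways crossing.
By \eqref{box}, this has probability at most $4(1-c_2)^\Lambda$.
For fixed $z$ the boxes \eqref{sides} have disjoint horizontal extents, so different scales are independent.

Let $\mathcal G$ be the event that every vertex of $[-1,2W]\times[0,S]$ has fewer than $\ell/2$ bad scales.
Then
\[
\P(\mathcal G^c)\le CL^{2k}2^\ell\big(4(1-c_2)^\Lambda\big)^{\ell/2}.
\]
We fix $\Lambda$ so that this tends to $0$.

\medskip\noindent\emph{Step 2: the exploration.}
We work in the strip $\{x\ge-1,\ 0\le t\le S\}$.
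Its vertices with $x\in\{-1,0\}$ form an oriented path from the origin, which we call the \emph{source}.

In each of $m$ rounds, mark every edge independently with probability $2^{-\delta k}/m$.
Given the open edges, the set of closed edges that are marked in some round is stochastically dominated by the set of closed edges with $U_e\le p_c+(1-p_c)2^{-\delta k}$.
So it is enough to find an oriented crossing with at most $m$ closed edges, all of them marked.

Let $\C_0$ be the set of vertices that can be reached from the source by open oriented paths.
To get $\C_{i+1}$ from $\C_i$, first add the upper endpoints of the edges that start in $\C_i$ and are marked in round $i+1$.
Then add everything that can be reached from them by open oriented paths.
Every vertex of $\C_i$ is the end of an oriented path in $\C_i$ that starts at the origin, follows the source, and then uses at most $i$ closed edges, all marked.

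Let $\F_i$ be generated by $\C_0,\dots,\C_i$, the marks of the first $i$ rounds, and the states of the edges that start in $\C_i$.
Given $\F_i$, the other states and the later marks have their original product law.
Let $E_i$ be the event that $\C_i\subset\{x<2W\}$.
We will show that for $i<m$,
\begin{equation}\label{round}
\P(E_{i+1})\le(1-c_*)\P(E_i)+o(1)\qquad\text{as }k\to\infty,
\end{equation}
where $c_*>0$ does not depend on $m$.
On $E_m^c$ the required crossing exists.
So the proposition follows by choosing $m$ with $(1-c_*)^m<\eta$.

\medskip\noindent\emph{Step 3: successive leftmost routes.}
Condition on $\F_i$ and assume that $E_i$ occurs.
Call an edge \emph{usable} if it is open or if it starts in $\C_i$.
A \emph{route} is an oriented path of usable edges in the strip from the origin to $[3W,\infty)\times\{S\}$.
Its \emph{exit} is the edge that follows its last vertex in $\C_i$.
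All later edges of the route are open.
Hence $E_{i+1}$ fails if the exit of some route is marked in round $i+1$.

The pointwise minimum of two routes is a route made of their edges.
So we can define $\pi_r$ recursively as the leftmost route that avoids $e_1,\dots,e_{r-1}$, if there is one, and $e_r$ as its exit.
Let $(x_r,t_r)$ be the lower endpoint of $e_r$.
The exits are distinct and $\pi_1\le\pi_2\le\cdots$.
Since $x_r<2W$, we have $t_r\le S-W$.
Whether $\pi_1,\dots,\pi_r$ are equal to given paths depends only on the edges with both endpoints weakly to the left of the last of these paths.

Let $A_r$ be the event that $\pi_p$ exists and $t_p\ge S/2-(p-1)s$ for all $p\le r$.
The usable edges dominate a critical percolation.
Consider the corridor
\[
[0,W]\times[S/2,3S/4]\to[3W,4W]\times[S/2,3S/4]\to[3W,4W]\times[3S/4,S].
\]
By Lemma~\ref{lem:boxes} and the Harris inequality, both legs have usable oriented crossings with conditional probability at least some $c_*>0$.
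In that case some route visits the source at a height at least $S/2$, and therefore so does $\pi_1$.
Thus
\begin{equation}\label{start}
\P(E_i\cap A_1)\ge c_*\P(E_i).
\end{equation}

\medskip\noindent\emph{Step 4: bypassing an exit.}
Let $r<M$.
Condition also on $\pi_1,\dots,\pi_r$ and assume that $A_r$ occurs.
Put $z=(x_r,t_r)$, and note that $s\le t_r\le S-s$.
Using only $\F_i$ and $z$, choose a path $\gamma$ in $\C_i$ from the origin to $z$ as in Step 2.
Let $\psi$ be $\gamma$ followed by the part of $\pi_r$ after $z$.
No exit lies on $\gamma$, so $\psi$ is a route that avoids $e_1,\dots,e_{r-1}$.
Hence $\psi\ge\pi_r$.

Call $j\in(\ell,2\ell]$ \emph{straight} if $|\psi(t)-x_r|<2\Lambda W_j$ whenever $|t-t_r|\le S_j$.
If $j$ is not straight, then $\psi$ crosses one of the boxes \eqref{sides} sideways.
So either $j$ is bad at $z$ or this box contains a closed edge of $\psi$.
The edges of the source lie in at most one of the boxes \eqref{sides}, and $\psi$ has at most $m$ other closed edges.
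Therefore on $\mathcal G$ there are at least $\ell/2-m-1\ge\ell/3$ straight scales, for large $k$.
We do not condition on $\mathcal G$: the straight scales are determined by what we have already conditioned on.

The routes $\pi_1,\dots,\pi_r$ give no further information on the edges that have an endpoint strictly to the right of $\psi$.
Keep the states of those among them that are in the strip and do not start in $\C_i$.
Sample all other edges of $\L$ afresh.
Conditionally, this gives a critical percolation $\omega$.
Every $\omega$-open edge of the strip with an endpoint strictly to the right of $\psi$ is usable.

For each straight $j$, put $I=[\Lambda W_j,2\Lambda W_j]$ and $J=[S_j/2,S_j]$.
Consider the translate by $z$ of the corridor
\[
(-I)\times(-J)\to I\times(-J)\to I\times J\to(-I)\times J .
\]
For different $j$ these corridors are disjoint.
By Lemma~\ref{lem:boxes} and the Harris inequality, all three legs have $\omega$-open crossings with probability at least some $c(\Lambda)>0$.

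Suppose that this happens for a straight $j$.
Lemma~\ref{lem:corridor} gives an $\omega$-open oriented path $\lambda$ that starts and ends strictly to the left of $\psi$ and has $\lambda(t_r)>x_r$.
Let $t'<t_r<t''$ be the heights closest to $t_r$ at which $\lambda$ meets $\psi$.
Replace $\psi$ by $\lambda$ on $[t',t'']$, and call the result $\psi'$.
This removes $e_r$.
Every new edge has an endpoint strictly to the right of $\psi$, so it is usable and it differs from $e_1,\dots,e_r$.
Hence $\psi'$ is a route that avoids $e_1,\dots,e_r$.
So $\pi_{r+1}$ exists and $\pi_r\le\pi_{r+1}\le\psi'$.
In particular
\[
\pi_{r+1}(t')\le\gamma(t'),\qquad\pi_{r+1}(t_r)\ge\gamma(t_r).
\]
Thus $\pi_{r+1}$ meets $\gamma\subset\C_i$ at a height at least $t'\ge t_r-s$, and $A_{r+1}$ occurs.
We have shown that
\begin{equation}\label{step}
\P(E_i\cap A_r\cap A_{r+1}^c\cap\mathcal G)\le(1-c(\Lambda))^{\ell/3}.
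\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Fix $\delta$ so small that the right-hand side of \eqref{step} is $O(2^{-3\delta k})$.
Summing over $r<M$ and using \eqref{start}, we get $\P(E_i\cap A_M)\ge c_*\P(E_i)-o(1)$.
On $E_i\cap A_M$ we have found $M$ distinct exits without looking at the marks of round $i+1$.
The conditional probability that none of them is marked in that round is $(1-2^{-\delta k}/m)^M$, which tends to $0$.
This proves \eqref{round}.
\end{proof}

\subsection{Moments of crossing costs}\label{ss:moments}

We use the squaring recursion of the usual finite-size criteria, see for instance Section 3 of~\cite{DTT18}, with costs attached to the crossings.

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Proposition~\ref{prop:sparse} gives $b_k\le Ca_{\lfloor\delta k\rfloor}$ for large $k$.
After increasing $C$, this holds for all $k$.
Splitting the sum that defines $\beta_k$ at $j=k/2$ gives $\beta_k\le C\oa_k$.
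As in the proof of Lemma~\ref{lem:wild}, a union bound over the edges shows that $\P(0<h_k<\ua_k)\to0$.
By \eqref{Gamma} we get $\P(h_k\ge\ua_k)>\eta$ for large $k$, and so $b_k\ge\ua_k$.

By Lemma~\ref{lem:boxes} and the bound $\beta_{k-m}\le2^m\beta_k$, it is enough to prove the other claims when $Z$ is the cost of a domino of scale $k$.
Let $f_k(x)=\max(\P(h_k>x),\P(v_k>x))$.
A sideways domino of scale $k+1$ consists of two boxes of height $LS_k/2$.
An upward one contains two boxes of width $2W_k$ and full height, with disjoint interiors.
The two crossing costs are independent, and either of them bounds the cost of the domino.
By (S1), (S2) and Lemma~\ref{lem:ratio}, each is bounded by a sum of at most $D$ domino costs of scale $k$.
Hence $f_{k+1}(Dx)\le(Df_k(x))^2$, and by induction
\begin{equation}\label{squaring}
D^2f_k(D^jx)\le\big(D^2f_{k-j}(x)\big)^{2^j},\qquad0\le j\le k.
\end{equation}

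We have $D^2f_{k-j}(b_{k-j})\le1/2$ by \eqref{Gamma} and \eqref{quantile}, and $b_{k-j}\le2^j\beta_k$.
Therefore
\begin{equation}\label{tail}
\P\big(Z>(2D)^j\beta_k\big)\le2^{-2^j},\qquad0\le j\le k.
\end{equation}
This gives $\E\min(Z,1)\le C\beta_k+2^{-2^k}\le C\beta_k$.

Now let $\E\tau_e<\infty$.
Dominoes of scale $0$ have oriented crossings, so $D^2f_0(x)\le C/x$ by Markov's inequality.
For $l\ge0$ we have $(2D)^{k+l}\beta_k\ge D^k(2D)^l$.
Using \eqref{squaring} and \eqref{tail} with $j=k$, we get for $k\ge4$ that
\[
\P\big(Z>(2D)^{k+l}\beta_k\big)\le\min\big(1/2,\,C(2D)^{-l}\big)^{2^k}\le C'2^{-2^k}(2D)^{-9l}.
\]
Together with \eqref{tail}, this shows that $\sum_{j\ge0}(2D)^{8j}\P(Z>(2D)^j\beta_k)$ is bounded uniformly in $k\ge4$.
Hence $\|Z\|_8\le C\beta_k$.
\end{proof}

\subsection{Joining an optimal path to the reference path}\label{ss:glue}

We enter the optimal path at its first tame scale and leave it at its last one.
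There may be many wild scales outside this range.
On those scales, however, the reference path is cheaper on average than the part that it replaces.

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Let $\pi$ be an optimal path for $X_{i,j}$.
Define the nonnegative variables
\[
\Xi=\max_{i<k\le j}\Big(R_k^*+\sum_{i<l<k}(R_l-Y_l)\Big),\qquad
\Xi'=\max_{i<k\le j}\Big(R_k^*+\sum_{k<l\le j}(R_l-Y_l)\Big).
\]
We claim that
\begin{equation}\label{Xi}
0\le T(z_i,z_j)-X_{i,j}\le\Xi+\Xi'.
\end{equation}
If $\pi$ is wild at every scale, then by Lemmas~\ref{lem:wild} and~\ref{lem:tame} the difference is at most $\sum_{i<l\le j}(R_l-Y_l)\le\Xi$.
Otherwise let $k\le k'$ be the first and the last tame scale.
Go through $z_i,\dots,z_{k-1}$ to $y_k$, follow $\pi$ to $y'_{k'}$, and continue through $z_{k'},\dots,z_j$.
The middle part omits all $\pi^l$ with $l<k$ or $l>k'$, and each of these costs at least $Y_l$.
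Lemma~\ref{lem:tame} bounds the costs of the other two parts, and \eqref{Xi} follows.

By \eqref{Ylower} we have $\E Y_l\ge2(C_0+1)b_l$ if $K$ is large.
Let $\alpha=\sup_{l\ge i}\beta_l$, so that $\alpha\le C\oa_i$.
By \eqref{Rbound} and \eqref{betasum}, every integer interval $\mathcal I\subset(i,j]$ satisfies
\begin{equation}\label{drift}
\sum_{l\in\mathcal I}\E(R_l-Y_l)\le(C_0+1)\alpha-\sum_{l\in\mathcal I}\beta_l .
\end{equation}
Put $s_k=\sum_{i<l\le k}\beta_l$, and let $M_k$ be $\sum_{i<l<k}(R_l-Y_l)$ minus its mean.
Then \eqref{drift} gives
\[
\Xi\le C\alpha+\max_{i<k\le j}(R_k^*+M_k-s_k).
\]

The $Y_l$ are independent, and so are the $R_l$ within each residue class modulo $3$.
The variables $Y_l,R_l,R_l^*$ have $L^8$ norm at most $C\beta_l$.
For $y>0$, the sum of $\beta_l^2$ over the indices with $s_l\le y$ is at most $\alpha y$.
Apply Doob's inequality and \eqref{MZ} to each of these four sequences of independent variables, and bound $\max_k(R_k^*)^8$ by the sum.
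This yields
\[
\Big\|\max_{k:\,s_k\le y}(R_k^*+|M_k|)\Big\|_8\le C\sqrt{\alpha y},
\]
where an empty maximum is zero.

Suppose that $R_k^*+M_k-s_k>x>0$.
Let $y$ be the smallest of $x,2x,4x,\dots$ with $s_k\le y$.
Then $R_k^*+M_k>y/2$.
By Markov's inequality,
\[
\P\Big(\max_{i<k\le j}(R_k^*+M_k-s_k)>x\Big)\le\sum_{r\ge0}C\Big(\frac\alpha{2^rx}\Big)^4\le C\Big(\frac\alpha x\Big)^4 .
\]
Hence $\|\Xi\|_3\le C\alpha$.
Since \eqref{drift} holds for all intervals, the same argument with the scales in reverse order gives $\|\Xi'\|_3\le C\alpha$.
The proposition now follows from \eqref{Xi}.
\end{proof}

\end{document}
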